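\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tj}{\tilde\jmath}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pf}{\smallskip\noindent{\bf Proof:} }

\title{Radiative expansion of a rotating vortex pair in the 2D Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider two vortices of degree one, initially at distance $2D$, in the planar Gross--Pitaevskii equation. Ovchinnikov and Sigal predicted in 1998 that the pair emits sound as it rotates, and that the radius of its orbit grows like $(D^6+3\pi t)^{1/6}$. We prove this law in the limit of large $D$, up to any fixed multiple of the time $D^6$, hence over a number of revolutions of order $D^4$. The initial data are arbitrary small $H^1$ perturbations of the product of the two vortices. The proof compares the solution with a vortex pair and a quadrupole wave which are both read off from the solution itself. A Morawetz estimate for the short waves and dispersive estimates for the long waves show that this wave is the only one which removes angular momentum from the pair.
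\end{abstract}

\section{Introduction}

This paper concerns the long time motion of two vortices of the same sign in the Gross--Pitaevskii equation on $\R^2\simeq\mathbb{C}$:
\begin{eqnarray}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi&=&0,\label{eq:gp}\\
\Psi(0,x)&=&\Phi_D(x)+f_D(x),\qquad \Phi_D(x)=V_1(x-D)V_1(x+D).\label{eq:ic}
\end{eqnarray}
Here $V_n=\rho_n(r)e^{in\theta}$ is the stationary vortex of degree $n$, and
\begin{equation}\label{eq:small}
D\to\infty,\qquad \|f_D\|_{H^1}\to0 .
\end{equation}
The equation models superfluids and Bose--Einstein condensates. At zero temperature their vortices lose energy by emitting sound, and the rotating pair is the basic example of this process \cite{pi}.

To leading order, distant vortices move like point vortices in an ideal fluid \cite{neu}. For the data \eqref{eq:ic} they sit at $\pm a(t)$, where $a'=ia/|a|^2$, and they rotate with period $2\pi D^2$. The point vortex law was proved by Colliander and Jerrard \cite{cj} and by Lin and Xin \cite{lx}, and in the whole plane by Bethuel, Jerrard and Smets \cite{bjs}. In our units these results cover times of order $D^2$. The quantitative estimates of Jerrard and Spirn \cite{js} reach times of order $D^2\log D$. Ovchinnikov and Sigal \cite{os} computed formally the sound emitted by the pair. They found that it drives the vortices apart on a much longer time scale:
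\begin{equation}\label{eq:os}
\frac{d}{dt}|a|^6=3\pi .
\end{equation}
Recently del Pino, Juneman and Musso \cite{djm} constructed solutions for which the first correction to the point vortex law is given by a linear wave equation, again for times of order $D^2$. For a single vortex, orbital stability was proved in \cite{gps}, where the question of describing several vortices on longer time scales is raised. Linear decay estimates for a single vortex are in \cite{cgp,lss}. To our knowledge \eqref{eq:os} has remained open.

Our main result, Theorem \ref{th:main}, proves \eqref{eq:os} for $0\le t\le\tau_0D^6$, with $\tau_0$ arbitrary. One ingredient, a moving reference state, is shared with the work of Kirr and Zarnescu on small ground states \cite{kz}. They give up a fixed reference state and expand around a projection of the solution which moves with it. The remainder then enters the modulation equations only quadratically, and the radiation is estimated from Duhamel's formula with dispersive kernels. We use a moving reference on the manifold of vortex pairs, and also for the radiation: our reference wave is driven by the actual quadrupole moment of the solution. We therefore never have to predict the angle of rotation, which reaches size $D^4$. Because the error in the point vortex law is quadratic in the remainder, the energy of the remainder obeys a linear Gronwall inequality in the slow time $t/D^6$.

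The main difficulty is that we know the remainder only to be $o(1)$ in energy. Sound of that size, if it returned often to the pair, could change $|a|$ long before the time $D^6$. We exclude this by computing the flux of angular momentum through a circle of radius slightly smaller than the wavelength $D^2$. Section \ref{se:loc} controls the short waves by an estimate of Morawetz type \cite{mo} for their pseudomomentum, a notion from the theory of waves on a mean flow \cite{am}. Section \ref{se:lin} controls the long waves by treating the stress tensor as a source, as in the theories of aerodynamic sound of Lighthill \cite{li} and M\"ohring \cite{moh}. No spectral information on the vortex cores is used.

We stress that the result concerns the limit of large separation, in which \eqref{eq:os} was derived. It does not describe the limit $t\to\infty$ for a fixed $D$.

\bigskip\noindent{\bf Notations:} $(r,\theta)$ are polar coordinates, $x^\perp=(-x_2,x_1)$, $x\wedge y=x^\perp\cdot y$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $x^2$ is the complex square of $x$.

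$\chi$ is a smooth radial cutoff, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and $\chi_L=\chi(\cdot/L)$.

$k\ge0$ is smooth, radial, supported in $r\le1$ and of integral one, and $k_\lambda=\lambda^{-2}k(\cdot/\lambda)$.

$\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and the scalar product of $L^2(\R^2)$.

Constants may depend on $\tau_0$, and $o(1)$ refers to $D\to\infty$, uniformly in time. We fix a small absolute constant $\sigma>0$. We write $F\ls_*G$ if $F\ls D^{C\sigma}G$, with $C$ absolute and independent of $\sigma$. Finally
$$R=D^{2-\sigma},\qquad\lambda_0=D^{2-7\sigma}.$$

\section{Preliminaries. The manifold of vortex pairs.}\label{se:prelim}

Write $V=V_2$ and $\rho=\rho_2$. We recall that $1-\rho_n^2=O(r^{-2})$ and $\rho_n'=O(r^{-3})$, see \cite{hh}. The energy density, the current and the stress are
$$e(\Psi)=\tfrac12|\nabla\Psi|^2+\tfrac14(|\Psi|^2-1)^2,\quad j(\Psi)=\Im(\overline\Psi\nabla\Psi),\quad
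T(\Psi)=2\Re(\nabla\overline\Psi\otimes\nabla\Psi)+\tfrac12(|\Psi|^2-1)^2I.$$
The data \eqref{eq:ic} belong to $V+H^1$. By \cite{bs} there is a unique solution in $C(\R,V+H^1)$, and it conserves
$$\mathcal E(\Psi)=\lim_{L\to\infty}\Big(\int_{r<L}e(\Psi)-4\pi\log L\Big).$$
Define $\gamma$ by $\int_{r<L}e(V_1)=\pi\log L+\gamma+o(1)$ as $L\to\infty$. Since $V_1$ is locally minimizing \cite{mi}, this is the core constant of \cite{bbh}. The standard expansion of the energy of a product of vortices gives
\begin{equation}\label{eq:E0}
\mathcal E(\Psi)=\mathcal E(\Phi_D)+o(1)=2\gamma-2\pi\log(2D)+o(1).
\end{equation}
Put $\tilde n=|\Psi|^2-\rho^2$, $\tj=j(\Psi)-j(V)$ and $\tilde T=T(\Psi)-T(V)$. The local conservation laws for mass and momentum read, in the sense of distributions,
\begin{equation}\label{eq:cons}
\partial_t\tilde n+2\dv\tj=0,\qquad \partial_t\tj+\nabla(\tilde n-\tfrac12\Delta\tilde n)=-\dv\tilde T .
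\end{equation}

The {\it rescaled vorticity} of $\Psi$ is the distribution $\zeta\mapsto\int\zeta(x/D)\curl j(\Psi)$. Its convergence in a ball is understood in the norm dual to compactly supported Lipschitz functions. We use two known results, see \cite{jso} for (i) and \cite{ap,cj} for (ii).

\begin{proposition}\label{pr:gl}
Fix $L>0$ and let $\Psi_D\in H^1(\{r<LD\})$, $D\to\infty$.
\begin{itemize}
\item[(i)] If $\int_{r<LD}e(\Psi_D)\le(2\pi+o(1))\log D$, then a subsequence of the rescaled vorticities converges in $r<L$ to $2\pi\sum d_i\delta_{\alpha_i}$, with $d_i\in\mathbb Z$ and $\sum|d_i|\le2$.
\item[(ii)] If the rescaled vorticities converge to $2\pi\delta_0$ in $r<L$, then $\int_{r<LD}e(\Psi_D)\ge\pi\log(LD)+\gamma-o(1)$.
\end{itemize}
\end{proposition}

We project the solution on the manifold of pairs by means of its angular momentum and its quadrupole moment:
\begin{equation}\label{def:sA}
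s(t)=-\frac1{2\pi D^2}\int\chi_R\,(x\wedge\tj-2\tilde n),\qquad
A(t)=\frac1{4\pi D^2}\int x^2\chi_{D^{3/2}}\curl\tj .
\end{equation}
Away from the pair we write $\Psi=Vu$ and $\eta=|u|^2-1$, and we use the local norms
$$\beta(t,x)^2=\int_{B(x,3)}|\nabla u|^2,\qquad\ep(t,x)^2=\int_{B(x,3)}|\nabla u|^2+\eta^2 .$$
Let $s_0=2(1+3\pi\tau_0)^{1/3}$, $R_0=4\sqrt{s_0}\,D$ and $\chi_*=\chi_{2R_0}$. The following bootstrap hypothesis is in force in all the lemmas below and in Sections \ref{se:loc} and \ref{se:lin}. In it $\delta$ is a small absolute constant and $E_0=E_0(\tau_0)$ is large.

\bigskip\noindent{\bf (H1)} On an interval $[0,t_*]$ with $t_*\le\tau_0D^6$ we have:
\begin{itemize}
\item[(i)] $\ep\le\delta$ for $r\ge R_0$, and $\int_{r\ge R_0}\ep^2\le E_0$;
\item[(ii)] $1/2\le s\le s_0$.
\end{itemize}

\noindent For large $D$ these inequalities are strict at $t=0$, and $s(0),A(0)\to1$. Time norms are taken over $[0,t_*]$. We write $F=O_q(G)$ if $\|F\|_{L^q(B(x,1))}\le C_qG(x)$ for $r\ge R_0$, with $C_q$ independent of $\tau_0$.

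The first lemma is a local version of G\'erard's decomposition \cite{ge}.

\begin{lemma}\label{le:ext}
For $r\ge R_0$ we have $u=e^{i\varphi}(1+w)$, where $\varphi$ is real, single valued and smooth in $x$. With $v=\nabla\varphi$ and $w=w_1+iw_2$,
\begin{equation}\label{eq:uw}
v=O_\infty(\beta),\quad \nabla w=O_2(\beta),\quad w=O_q(\ep)\ \ (q<\infty),\quad j(u)=\nabla(\varphi+w_2)+p,
\end{equation}
where $p=\Im(\overline w\nabla w)+\eta v=O_1(\ep^2)$. Moreover
\begin{equation}\label{eq:far}
\tj=\nabla(\varphi+w_2)+O_1(\ep^2+\ep/r),\qquad \tilde T=O_1(\ep^2+\ep/r),\qquad \int_{r<5R_0}e(\Psi)=2\pi\log D+O(1).
\end{equation}
On the whole plane $\tj$ is the sum of a gradient and a field $\tilde p$. This field is $O_1(\ep^2+\ep/r)$ for $r\ge5R_0$, and
\begin{equation}\label{eq:near}
\int_{r<5R_0}|\tilde p|+|\tj|+|\tilde n|\ls D\log D,\qquad \int_{r<5R_0}|\tilde T|+\Big|\int_{r<5R_0}\tilde p\,\Big|\ls\log D .
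\end{equation}
\end{lemma}

\pf On $B(x,3)$ the function $u$ differs from its mean by $O(\beta)$ in every $L^q$, $q<\infty$, and the mean has modulus $1+O(\ep)$. Hence $U=k*u$ satisfies $|U|=1+O_\infty(\ep)$ and $u-U=O_q(\beta)$, and its derivatives are $O_\infty(\beta)$. Its winding number is zero at $t=0$, and so at all times. We define $\varphi$ by $U=|U|e^{i\varphi}$. This gives \eqref{eq:uw}. The first two formulas in \eqref{eq:far} follow by expanding $j(Vu)$ and $T(Vu)$.

The equation for $V$ gives
$$e(\Psi)-e(V)=\tfrac12\rho^2|\nabla u|^2+\tfrac14\rho^4\eta^2+2\rho^2\nabla\theta\cdot j(u)+\tfrac12\dv(\eta\rho\nabla\rho).$$
The gradient part of $j(u)$ contributes zero on each circle. So the integral of this expression against $1-\chi_*$ is $O(1)$, and \eqref{eq:E0} gives the last formula in \eqref{eq:far}.

Set $\tilde p=\tj-\nabla[(1-\chi_*)(\varphi+w_2-c_0)]$, where $c_0$ is the mean of $\varphi+w_2$ over $2R_0<r<4R_0$. By the Cauchy--Schwarz and Poincar\'e inequalities, only the bound on $\int\tilde p$ remains to be proved. Let $Y=\nabla^\perp(x_i\chi_{D^6})$. By \eqref{eq:cons} and \eqref{eq:far}, $\frac d{dt}\int Y\cdot\tj=O(D^{-6})$. At $t=0$ the field $j(\Phi_D)-j(V)$ is odd while $Y$ is even. Also $j(\Phi_D+f_D)-j(\Phi_D)$ is a gradient plus $O(|f_D||\nabla\Phi_D|+|f_D||\nabla f_D|)$. Thus $\int Y\cdot\tilde p=\int Y\cdot\tj=O(\log D)$ at all times. The region $r\ge5R_0$ contributes $O(\log D)$ to this integral. $\Box$

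\begin{lemma}\label{le:proj}
We have $|A|=s+o(1)$. Let $a=D\sqrt A$ be the continuous branch with $a(0)=D+o(D)$. In any fixed ball, the rescaled vorticity of $\Psi(t)$ differs from $2\pi(\delta_{a/D}+\delta_{-a/D})$ by $o(1)$.
\end{lemma}

\pf By \eqref{eq:far}, a divergence free field $Y$ with compact support in $r>R_0$ satisfies
\begin{equation}\label{eq:divfree}
\Big|\int Y\cdot\tj\,\Big|\ls\sum_{L\ \rm dyadic}\ \sup_{L\le r\le2L}|Y| .
\end{equation}
Take any sequence of times and apply Proposition \ref{pr:gl}(i) in $r<5R_0$. The rescaled vorticity of $V$ tends to $4\pi\delta_0$. By \eqref{eq:divfree} no vorticity survives in $r>R_0$, and $\int\chi_*\curl\tj\to0$. Hence the limit is $2\pi(\delta_\alpha+\delta_{\alpha'})$. By \eqref{eq:near}, $\int x\chi_*\curl\tj=O(\log D)$, so $\alpha'=-\alpha$.

Now $\chi_Rx^\perp=\nabla^\perp\zeta$, where $\zeta=r^2/2$ for $r\le R$. We split $\zeta=\chi_*\zeta+(1-\chi_*)\zeta$, and use \eqref{eq:divfree} together with $|\int\chi_R\tilde n|\ls R\log D$. This gives $s\to|\alpha|^2$. In the same way $A\to\alpha^2$. $\Box$

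\smallskip
The current of the pair is $j_*=\nabla^\perp G$, where $G=\log(|x^2-a^2|/D^2)$. For small fixed $\varrho>0$ we define the cores, and the energy density of the remainder, by
$$\Omega_\varrho=\{|x^2-a^2|<2\varrho D|a|\},\qquad e_*=\tfrac12|\nabla\Psi-ij_*\Psi|^2+\tfrac14(|\Psi|^2-1)^2 .$$
Waves longer than $\lambda$ are described by
\begin{equation}\label{def:Z}
n=k_\lambda*\tilde n,\qquad J=k_\lambda*\tj=\nabla\psi+b,\quad\dv b=0,\qquad Z=\tfrac12(2-\Delta)^{1/2}n+i|\nabla|\psi .
\end{equation}
Here $\nabla\psi+b$ is the Helmholtz decomposition in $L^2$. Until the end of Section \ref{se:main} we take $\lambda=\lambda_0$. The part of the energy released by the pair which is not carried by long waves is
$$X_D(t)=\pi\log s(t)-\tfrac12\|Z(t)\|^2 .$$

\begin{lemma}\label{le:en}
Let $S_0=B(0,D/\varrho)\cup B(x_0,3)$, with $x_0$ arbitrary. Then
$$\int_{\R^2\setminus\Omega_\varrho}e_*\le\pi\log s+C\varrho+o(1),\qquad\int_{S_0\setminus\Omega_\varrho}e_*\le X_D+C\varrho+o(1).$$
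In particular $X_D\ge-o(1)$, $\|Z\|\ls1$ and $\|Z(0)\|=o(1)$.
\end{lemma}

\pf We have
$$e(\Psi)=e_*+\tfrac12|j_*|^2+j_*\cdot(j(\Psi)-j_*)-\tfrac12|j_*|^2(|\Psi|^2-1).$$
Outside $\Omega_\varrho$ the last term has integral $o(1)$. So does the third term. Indeed, the restriction of $j_*$ to the complement of $\Omega_\varrho$ is $\nabla^\perp G_\varrho$, where $G_\varrho=\max(G,\log(2\varrho|a|/D))$. Lemma \ref{le:proj} applies to $\chi_*G_\varrho$. On the support of $1-\chi_*$, the field $j(\Psi)-j_*$ is a gradient plus $O_1(\ep^2+\ep/r+r^{-3})$. The gradient leaves no boundary term at infinity, because the radial component of $j_*$ has zero mean and size $D^2r^{-3}$. The other terms contribute $O(1/D)$.

By Green's formula, the integral of $\frac12|j_*|^2$ over $\{r<L\}\setminus\Omega_\varrho$ equals $4\pi\log L-2\pi\log(2\varrho D|a|)$, up to a term which vanishes as $L\to\infty$. The set $\Omega_\varrho$ contains the discs of radius $\varrho(1-C\varrho)D$ around $\pm a$. By Proposition \ref{pr:gl}(ii) it carries an energy of at least $2\pi\log(\varrho D)+2\gamma-C\varrho-o(1)$. Comparison with \eqref{eq:E0} proves the first inequality.

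Convolution with $k_{\lambda_0}$ is a contraction in $L^2$. It maps functions with $L^1$ norm $O(D\log D)$ to functions with $L^2$ norm $o(1)$. Up to such functions, and up to $o(1)$ in $L^2$, the fields $\tj$ and $\tilde n$ vanish on $S_0$, and elsewhere they are bounded by $|\nabla\Psi-ij_*\Psi|$ and $||\Psi|^2-1|$ respectively. Since $\|\nabla n\|=o(1)$, we get
$$\tfrac12\|Z\|^2\le\tfrac14\|n\|^2+\tfrac12\|J\|^2+o(1)\le\int_{\R^2\setminus S_0}e_*+o(1).$$
Subtracting this from the first inequality gives the second. $\Box$

\smallskip
The modulation equation is obtained as in \cite{cj,lx}. What matters for us is that its error is of order $X$, and not $X^{1/2}$.

\begin{lemma}\label{le:mod}
Suppose that $X_D\le X+o(1)$ on intervals $[t_D,t_D+h_0D^2]\subset[0,t_*]$. Then a subsequence of the functions $\alpha_D(h)=a(t_D+hD^2)/D$ converges uniformly on $[0,h_0]$ to a Lipschitz function $\alpha$, and $|\alpha'-i\alpha/|\alpha|^2|\ls X$.
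\end{lemma}

\pf We work in the variables $y=x/D$ and $h$. Fix $h_1$. Let $\zeta$ be supported within distance $1/2$ of $\alpha_D(h_1)$, with $\zeta(y)=y$ within distance $1/4$. By \eqref{eq:cons},
\begin{equation}\label{eq:vort}
\frac d{dh}\int\zeta\curl j(\Psi)=-2\int\nabla\nabla^\perp\zeta:\Re(\nabla\overline\Psi\otimes\nabla\Psi).
\end{equation}
As long as $|\alpha_D(h)-\alpha_D(h_1)|\le1/8$, the integral on the left is $2\pi\alpha_D+o(1)$, and the right side is bounded by Lemma \ref{le:en}. Since $\alpha_D$ is continuous, this situation lasts for a time of order one. The compactness and the Lipschitz bound follow.

Expand the right side of \eqref{eq:vort} around $\nabla\Psi=ij_*\Psi$. The term $j_*\otimes j_*$ gives $2\pi i\alpha/|\alpha|^2$ in the limit, by the usual residue computation. The quadratic term is $O(X+\varrho)+o(1)$, with $\varrho$ arbitrarily small.

After integration in $h$, the linear term has the form $\iint Y\cdot(j(\Psi)-j_*)+o(1)$, where $Y$ is smooth and compactly supported in $y$ and Lipschitz in $h$. Write $Y=\nabla f_1+\nabla^\perp f_2$ with $f_i=O(1/|y|)$, and cut off $f_1,f_2$ at $|y|\sim H$. By Lemma \ref{le:en} the cutoff costs $O(1/H)$. The contribution of $f_2$ tends to zero by Lemma \ref{le:proj}. That of $f_1$ tends to zero by the continuity equation, since $|\Psi|^2\to1$ in $L^2_y$. Letting $H\to\infty$ shows that the linear term vanishes in the limit. $\Box$

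\section{The Main Result}\label{se:main}

\begin{theorem}\label{th:main}
Let $\Psi$ solve \eqref{eq:gp}--\eqref{eq:ic}, assume \eqref{eq:small}, and fix $\tau_0>0$. For large $D$ there is a continuous function $a:[0,\tau_0D^6]\to\mathbb C$, with $a(0)=D+o(D)$, such that
\begin{equation}\label{eq:law}
|a(t)|=(1+o(1))\,(D^6+3\pi t)^{1/6}
\end{equation}
uniformly on this interval. The following statements hold with the same uniformity.
\begin{itemize}
\item[(i)] The vortices are at $\pm a(t)$: for every compactly supported Lipschitz function $\zeta$,
$$\int\zeta(x/D)\curl j(\Psi(t))\,dx=2\pi\zeta(a(t)/D)+2\pi\zeta(-a(t)/D)+o(1).$$
\item[(ii)] They rotate like point vortices: if $|t'-t|\le D^2$, then
$a(t')=e^{i(t'-t)/|a(t)|^2}a(t)+o(D)$.
\item[(iii)] No sound remains around them: for every $\varrho>0$, the integral of $e_*$ over $B(0,D/\varrho)\setminus\Omega_\varrho$ is $o(1)$.
\item[(iv)] The energy released is carried by long waves: $\frac12\|Z(t)\|^2=\frac\pi3\log(1+3\pi t/D^6)+o(1)$.
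\end{itemize}
\end{theorem}

\begin{remark}
No symmetry, weight or additional regularity is required of $f_D$, and there is no condition on the rate in \eqref{eq:small}. By a diagonal argument $\tau_0$ may tend slowly to infinity with $D$. At the end of the interval we then have $|a(t)|/(3\pi t)^{1/6}\to1$.
\end{remark}

\noindent{\bf Proof of Theorem \ref{th:main}.} Let $t_*\le\tau_0D^6$ be the largest time for which (H1) holds. Put $\omega=|\nabla|(2-\Delta)^{1/2}$. For a symmetric tensor $\mathcal T$, put $g[\mathcal T]=-\Delta^{-1}\dv\dv(k_\lambda*\mathcal T)$. Then \eqref{eq:cons} gives
\begin{equation}\label{eq:Z}
(\partial_t+i\omega)Z=i|\nabla|g[\tilde T].
\end{equation}
Our reference wave $W$ is emitted by the quadrupole moment of the solution:
$$(\partial_t+i\omega)W=i|\nabla|g[T_0],\quad W(0)=0,\qquad
T_0=\begin{pmatrix}\Re q&\Im q\\ \Im q&-\Re q\end{pmatrix}\delta_0,\quad q=-i\pi D^2A'(t).$$
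Its energy is $\frac12\|W\|^2$. Its angular momentum is $\langle W,\cN W\rangle$, where $\cN=-i\omega^{-1}\partial_\theta$.

If $\xi=|\xi|e^{i\vartheta}$, then the Fourier transform of $g[T_0]$ is $-\hat k_\lambda(\xi)\Re(qe^{-2i\vartheta})$. Thus $W$ contains only the angular modes $\pm2$. We use $\nu=\pm D^2\omega(\xi)$ as the variable of integration for the mode $\pm2$, and integrate by parts once in time. This gives
\begin{equation}\label{eq:EL}
\tfrac12\|W(t)\|^2=\frac{\pi^2}{32}\int_\R|\nu|^3P_t(\nu)\,d\nu,\qquad
\frac{\langle W(t),\cN W(t)\rangle}{D^2}=\frac{\pi^2}8\int_\R\nu|\nu|P_t(\nu)\,d\nu,
\end{equation}
where
$$P_t(\nu)=c_D(\nu)\frac{|\nu\hat A_t(\nu)+O(1)|^2}{2\pi D^4},\qquad\hat A_t(\nu)=\frac1{D^2}\int_0^te^{-i\nu t'/D^2}A(t')\,dt' .$$
The factor $c_D=4\hat k_\lambda^2|\xi|^3\omega^{-3}\,d|\xi|/d\omega$ is nonnegative. It tends to $1$ locally uniformly in $\nu$, because $\lambda_0\ll D^2$. By Plancherel's theorem $\int_{-1}^1P_t\ls1$. Hence the same computation gives
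\begin{equation}\label{eq:NW}
\|\cN W\|\ls D^2(1+\|W\|).
\end{equation}

\begin{lemma}\label{le:bal}
For $0\le t\le t_*$ we have
$$\|W(t)\|\le\|Z(t)\|+o(1),\qquad 2\pi(s(t)-1)=D^{-2}\langle W(t),\cN W(t)\rangle+o(1).$$
\end{lemma}

Let us take this lemma for granted and pass to the limit $D\to\infty$. It suffices to work along subsequences, so assume that $t_*/D^6\to\tau_*$. The measure $|\hat A_t|^2d\nu/(2\pi D^4)$ has the characteristic function
$$C_D(h,t)=\frac1{D^6}\int A(t'+hD^2)\overline{A(t')}\,dt',$$
where both arguments of $A$ are restricted to $[0,t]$. By Lemma \ref{le:mod} with $X=\pi\log s_0$, this function is Lipschitz in $(h,t/D^6)$ up to $o(1)$. So a subsequence converges to a Lipschitz function $C(h,\tau)$. The increments of $C$ in $\tau$ are positive definite in $h$, because they are limits of the same autocorrelations over subintervals.

By the theorems of Bochner and L\'evy, and by disintegration, there are nonnegative measures $m_\tau$ on $\R$ such that
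$$\frac{|\hat A_{t_D}|^2d\nu}{2\pi D^4}\rightharpoonup\int_0^\tau m_{\tau'}\,d\tau'\qquad\mbox{whenever }t_D\le t_*,\ t_D/D^6\to\tau .$$
Since $\|W\|\ls1$, the range $|\nu|>H$ contributes $O(1/H)$ to the second integral in \eqref{eq:EL}. By Lemma \ref{le:bal}, $s(t_D)\to s_\infty(\tau)$ and $\limsup X_D(t_D)\le X(\tau)$, where
\begin{equation}\label{eq:lim}
s_\infty(\tau)=1+\frac\pi{16}\int_0^\tau\!\!\int\nu^3|\nu|\,dm_{\tau'}d\tau',\qquad
X(\tau)=\pi\log s_\infty(\tau)-\frac{\pi^2}{32}\int_0^\tau\!\!\int|\nu|^5dm_{\tau'}d\tau' .
\end{equation}
Both integrals converge absolutely. We have $X(0)=0$, and $X\ge0$ by Lemma \ref{le:en}.

By Lemma \ref{le:proj}, $m_\tau(\R)=s_\infty(\tau)^2$ for almost every $\tau$. Lemma \ref{le:mod} now applies with $X=X(\tau)$. For fixed $h\in(0,1]$ it gives
$$\limsup|A(t_D+hD^2)-e^{2ih/s_\infty(\tau)}A(t_D)|\ls hX(\tau).$$
We square this and average over time. For almost every $\tau$ and all rational $h\in(0,1]$ we obtain
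$$\int|e^{i\nu h}-e^{2ih/s_\infty}|^2dm_\tau\ls h^2X^2 .$$
Letting $h\to0$, Fatou's lemma yields
\begin{equation}\label{eq:var}
\int(\nu-2/s_\infty)^2\,dm_\tau\ls X(\tau)^2 .
\end{equation}
On the other hand, \eqref{eq:lim} gives
$$X'=\frac{\pi^2}{32}\int\nu^3|\nu|\Big(\frac2{s_\infty}-\nu\Big)dm_\tau .$$
The integrand is positive only for $0<\nu<2/s_\infty\le4$. Hence $X'\ls X$ by \eqref{eq:var}, and $X\equiv0$ by Gronwall's inequality. Now \eqref{eq:var} says that $m_\tau=s_\infty^2\delta_{2/s_\infty}$. Inserting this into \eqref{eq:lim} we find
$$s_\infty'=\pi s_\infty^{-2},\qquad\mbox{that is,}\qquad s_\infty^3=1+3\pi\tau .$$

Thus $s(t)^3=1+3\pi t/D^6+o(1)$ and $X_D=o(1)$, uniformly on $[0,t_*]$. This improves (H1)(ii). For $r\ge R_0-3$ we have
$$V\nabla u=\nabla\Psi-ij_*\Psi+O(D^2r^{-3})\Psi,\qquad\rho^2\eta=|\Psi|^2-1+O(r^{-2}).$$
So Lemma \ref{le:en} gives $\sup_{r\ge R_0}\ep=o(1)$. It also bounds $\int_{r\ge R_0}\ep^2$, for large $D$, by a constant which depends only on $s_0$. We choose $E_0$ larger than this constant, which improves (H1)(i). By continuity $t_*=\tau_0D^6$. The assertions of the theorem now follow from Lemmas \ref{le:proj}, \ref{le:en} and \ref{le:mod}.

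\smallskip
\noindent{\bf Proof of Lemma \ref{le:bal}:} We use the results of Sections \ref{se:loc} and \ref{se:lin}. By Theorems \ref{th:loc} and \ref{th:lin},
\begin{equation}\label{eq:mu}
\|\ep\|^2_{L^2_tL^2(r\sim L)}\ls_*L+D^{10}L^{-4}\quad(L\ge2R_0),\qquad \|n\|^2_{L^2_tL^2(r\le L)}\ls_*L\quad(L\ge D^2).
\end{equation}

{\it The source.} Since $\nabla\nabla^\perp x^2:\tilde T=-2i(\tilde T_{11}-\tilde T_{22})+4\tilde T_{12}$, equations \eqref{eq:cons} and \eqref{def:sA} give
$$q=\int_{r<D^{3/2}}\Big(\frac{\tilde T_{11}-\tilde T_{22}}2+i\tilde T_{12}\Big)+O\Big(\int_{r\sim D^{3/2}}|\tilde T|\Big),\qquad|q|\ls\log D .$$
By \eqref{eq:far}, $\|\tilde T\|_{L^1(r\sim L)}\ls\|\ep\|_{L^2(r\sim L)}$. We move the part of $\tilde T$ in $r<D^{3/2}$ to the origin along segments. This gives
\begin{equation}\label{eq:split}
\tilde T=T_0+q_0(t)I\delta_0+T',\qquad T'=T_1+\dv T_2+T_3 .
\end{equation}
Here $q_0$ is a scalar and $T_3$ is the restriction of $\tilde T$ to $r>D^4$. The terms $T_1,T_2$ are measures. By \eqref{eq:mu}, their total variations satisfy
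\begin{equation}\label{eq:T12}
\big\||T_1|(\R^2)\big\|_{L^2_t}\ls_*D^2,\qquad \sup_t|T_2|(\R^2)\ls_*D^{3/2}.
\end{equation}
Accordingly $Z=e^{-it\omega}Z(0)+W+W_0+Z'$. The wave $W_0$, emitted by $q_0I\delta_0$, is radial. It is therefore orthogonal to the angular modes $\pm2$.

{\it Interaction of $Z'$ with $W$.} By Duhamel's formula, the two quantities
$$\langle Z'(t),W(t)\rangle\qquad\mbox{and}\qquad\int_0^t\langle Z',\cN i|\nabla|g[T_0]\rangle\,dt'$$
are bounded by sums of terms $\iiint|q(t_1)|\,|\mathcal K(t_1-t_2,x)|\,|T_i(t_2,x)|$. The kernel $\mathcal K$ is as in Lemma \ref{le:ker}. Its order is $l=2$ for the first quantity and $l=1$ for the second, and one unit higher for $T_2$. We integrate first in $t_1$, using \eqref{eq:K1}. In the region $D^4<r<D^7$ this estimate gains a factor $D^{-1}$, and in $r>D^7$ we use \eqref{eq:K3}. With \eqref{eq:T12}, the result is
\begin{equation}\label{eq:pair}
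\ls_*D^{-2l-2}(D^5+D^{11/2}+D^5).
\end{equation}
So the first quantity is $o(1)$ and the second is $o(D^2)$. As $\|Z(0)\|=o(1)$, we get $\langle Z,W\rangle=\|W\|^2+o(1)(1+\|W\|)$. This proves the first assertion.

Next, by \eqref{def:Z}, $\int n\,\partial_\theta g[T_0]=2\Re\langle Z,\cN i|\nabla|g[T_0]\rangle$. After integration in time, the contribution of $Z(0)$ is $2\Re\langle e^{-it\omega}Z(0),\cN W(t)\rangle$, which is $o(D^2)$ by \eqref{eq:NW}. Hence
\begin{equation}\label{eq:torque}
\int_0^t\!\!\int n\,\partial_\theta g[T_0]=\langle W(t),\cN W(t)\rangle+o(D^2).
\end{equation}

{\it The flux of angular momentum.} Let $S=2\Re(\nabla\overline u\otimes\nabla u)$. We differentiate \eqref{def:sA} by means of \eqref{eq:cons}. The term $-2\tilde n$ cancels the contribution of $\partial_\theta V=2iV$, and we are left with
$$-2\pi D^2s'=2\int\chi_R'\,\Re(\partial_r\overline\Psi\,V\partial_\theta u)=\int r\chi_R'\rho^2S_{r\theta}.$$
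For a radial function $\zeta$ and a field $Y$, put $\mathcal F(\zeta,Y)=2\int_0^t\!\int\zeta'Y_r\,x\wedge Y$. Replacing $\rho^2S$ by $k_\lambda*S$ costs at most $C(\lambda_0/R)\|\ep\|_{L^2_tL^2(r\sim R)}^2$. So \eqref{eq:short} gives
\begin{equation}\label{eq:flux}
-2\pi D^2(s(t)-1)=\mathcal F(\chi_R,J)+o(D^2).
\end{equation}

Suppose that $\partial_tn+2\dv Y=0$ and $\partial_tY+\nabla(n-\frac12\Delta n)=F$. Testing the equation for $nY$ against $\zeta x^\perp$ gives
\begin{equation}\label{eq:ang}
\mathcal F(\zeta,Y)=\Big[\int\zeta n\,x\wedge Y\Big]_0^t-\int_0^t\!\!\int\zeta\Big(2(x\cdot Y)\curl Y+n\,x\wedge F+\tfrac12n\,\partial_\theta\Delta n\Big).
\end{equation}
The last term equals $\frac12\iint\zeta'\partial_rn\,\partial_\theta n$ up to sign. By \eqref{eq:mu} it is $o(1)$ in both applications below. Let $R_1=D^{9/4}$.

First take $Y=J$ and $\zeta=\chi_{R_1}-\chi_R$. On the support of $\zeta$, both $\curl J$ and $F=-\dv k_\lambda*\tilde T$ are $O(\lambda^{-2}\ep_*)$ by \eqref{eq:far}, with $\ep_*$ defined in \eqref{def:eps}. The space-time integral is therefore $\ls_*R_1^2D^{-4}$.

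Second, take $Y=\nabla\psi$ and $\zeta=\chi_{R_1}$. Then $\curl Y=0$ and $F=\nabla g[\tilde T]$. By \eqref{eq:b2} and \eqref{eq:mu}, $\|b\|_{L^2_tL^2(r\sim R_1)}\ls_*D^{3/4}$. Hence
$$|\mathcal F(\chi_{R_1},J)-\mathcal F(\chi_{R_1},\nabla\psi)|\ls_*D^{3/4}R_1^{1/2}=D^{15/8}.$$

When we subtract the two identities, the boundary terms combine to
$$\int\chi_R\,n\,x\wedge\nabla\psi-\int(\chi_{R_1}-\chi_R)\,n\,x\wedge b=O(R+R_1\|b\|)=o(D^2),$$
by \eqref{eq:b1}. We conclude that
$$\mathcal F(\chi_R,J)=-\int_0^t\!\!\int\chi_{R_1}n\,\partial_\theta g[\tilde T]+o(D^2).$$
Insert \eqref{eq:split}. The isotropic source gives a radial $g$ and drops out. By \eqref{eq:T12}, and since $\nabla g[T_3]=O(D^{-12})$ for $r\le2R_1$, we have $\|\nabla g[T']\|_{L^2_tL^2(r\le2R_1)}\ls_*D^{-3/2}$. So $T'$ contributes $\ls_*R_1^{3/2}D^{-3/2}=D^{15/8}$. Finally $|\partial_\theta g[T_0]|\ls r^{-2}\log D$, so removing the cutoff $\chi_{R_1}$ costs $\ls_*D^3R_1^{-1/2}=D^{15/8}$. For small $\sigma$ all these errors are $o(D^2)$. The second assertion follows from \eqref{eq:torque} and \eqref{eq:flux}.

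This completes the proofs of Lemma \ref{le:bal} and Theorem \ref{th:main}. $\Box$

\section{Local Decay Estimates}\label{se:loc}

In this section we bound the time which sound spends at a given distance from the pair. Put $\kappa=\sigma/20$ and
$$\mu(L)=\int_0^{t_*}\!\!\int_{L<r<2L}\ep^2,\qquad\Lambda(L)=\Big(\frac{D^6}L\Big)^{2\kappa}\Big(1+\frac{D^{10}}{L^5}\Big).$$
The second term in $\Lambda$ accounts for the incompressible quadrupole field of the pair.

\begin{theorem}\label{th:loc}
If $\delta$ is small enough, then $\mu(L)\ls(\log D)^CL\Lambda(L)$ for all $L\ge R_0$. Moreover, for $\lambda=\lambda_0$,
\begin{equation}\label{eq:short}
\int_0^{t_*}\!\!\int_{R/2<r<4R}|k_\lambda*S-2J\otimes J|+\frac{\lambda}R\,\ep^2=o(D^2).
\end{equation}
\end{theorem}

Write $\dot f=(\partial_t+B\cdot\nabla)f$, where $B=4\nabla\theta$. The function $u=\Psi/V$ solves
\begin{equation}\label{eq:u}
i\dot u+\Delta u-\eta u=H,\qquad H=-2\nabla\log\rho\cdot\nabla u-(1-\rho^2)\eta u=O_2(r^{-2}\ep).
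\end{equation}
We begin with a momentum law which contains no linear terms.

\begin{lemma}\label{le:id}
Let $\ell=\frac12\eta\dot\varphi+v\cdot j(u)$. For $r\ge R_0$ we have
\begin{eqnarray}
\dot\eta+2\dv j(u)&=&O_1(r^{-2}\ep),\label{eq:mass}\\
\dot\varphi+\eta&=&\dv\Gamma+O_2(\beta^2+r^{-2}\ep),\label{eq:bern}\\
\dot p+\dv S+\nabla(c-\ell+\dv P)&=&O_1(r^{-2}\ep^2),\label{eq:mom}
\end{eqnarray}
where $\Gamma=O_\infty(\beta)$, $\dv\Gamma=O_2(\beta)$, $P=O_1(\ep^2)$ and $c=O_1(\ep\beta^2+r^{-2}\ep^2)$. In particular
\begin{equation}\label{eq:ell}
-\ell=\tfrac12\eta^2+O_1(\ep\beta+r^{-2}\ep^2).
\end{equation}
\end{lemma}

\pf The right side of \eqref{eq:mass} is $2\Im(\overline uH)$. The commutator of $B\cdot\nabla$ with convolution by $k$, applied to $u$, is $O_\infty(r^{-2}\beta)$. Hence
$$\dot\varphi=\Im\frac{\dot U}U=\Re\frac{\Delta U-k*(\eta u)}U+O_\infty(r^{-2}\ep).$$
Taylor expansion around $U(x)$ gives $k*(\eta u)=(|U|^2-1)U+O_\infty(\beta^2)$. Also
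$$\Re(\Delta U/U)=\Delta\log|U|+O_\infty(\beta^2),\qquad\eta=|U|^2-1+2\Re(\overline U(u-U))+|u-U|^2 .$$
By Newton's theorem, $\delta_0-k=\Delta k^\flat$ for some $k^\flat\in L^2$ supported in the unit disc. Thus $u-U=\dv(k^\flat*\nabla u)$. This proves \eqref{eq:bern} with $\Gamma=\nabla\log|U|+2\Re(\overline U\,k^\flat*\nabla u)$.

To prove \eqref{eq:mom}, suppose first that $B=0$ and $H=0$. Then
$$\partial_tj(u)+\dv S+\nabla(\eta+\tfrac12\eta^2-\tfrac12\Delta\eta)=0 .$$
Multiplying \eqref{eq:u} by $e^{-i\varphi}$ and taking the real part, we get
$$\partial_t(\varphi+w_2)=\Delta w_1-2v\cdot\nabla w_2-w_2\dv v-|v|^2(1+w_1)-\eta-(\eta+\dot\varphi)w_1 .$$
We use \eqref{eq:uw} and $\eta=2w_1+|w|^2$. It follows that $\partial_tp+\dv S$ is minus the gradient of
$$-\ell-\dv(w_2v+\tfrac12\nabla|w|^2)+\tfrac12(\eta+\dot\varphi)|w|^2+v\cdot p-w_1|v|^2 .$$
Insert \eqref{eq:bern} and write $|w|^2\dv\Gamma=\dv(|w|^2\Gamma)-\Gamma\cdot\nabla|w|^2$. This gives the stated form of $c$ and $P$.

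In general, the equations for $\partial_tw$ and $\partial_tv$ contain the additional terms $-B\cdot\nabla w-iH_1$ and $-\nabla(B\cdot v)$, where $H_1=e^{-i\varphi}H$. Their contribution to $\partial_tp$ is
$$-B\cdot\nabla p-\sum_ip_i\nabla B_i+2\Re(\overline{H_1}\nabla w)-\nabla\Re(\overline wH_1)+2\Im(\overline uH)v .$$
The first term completes $\dot p$, the fourth goes into $c$, and the others are $O_1(r^{-2}\ep^2)$. The computation is justified by mollifying $w$, since $w\in L^\infty_tH^1_{loc}$ and $(i\partial_t+\Delta)w\in L^\infty_tL^2_{loc}$. $\Box$

\smallskip
We now remove the long waves from this law. Let $\lambda\ge R_0$ and $r\ge4\lambda$. In the rest of this section $f_\lambda$ stands for $k_\lambda*f$, and
\begin{equation}\label{def:eps}
\ep_*(t,x)^2=\lambda^{-2}\int_{B(x,2\lambda)}\ep^2,\qquad\mbox{so that}\quad\ep_*\ls\lambda^{-1}.
\end{equation}
Let $Y=e^{-i\varphi}\nabla u=\nabla w+i(1+w)v$. The stress of the short waves is the covariance matrix
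$$\Sigma=S_\lambda-2\Re(\overline{Y_\lambda}\otimes Y_\lambda)\ge0 .$$
By Lemma \ref{le:ext}, the differences $Y_\lambda-iv_\lambda$, $j(u)_\lambda-v_\lambda$, $J-v_\lambda$ and $n-\eta_\lambda$ are all $O(\lambda^{-1}\ep_*)$. In particular
\begin{equation}\label{eq:Sig}
S_\lambda=\Sigma+2v_\lambda\otimes v_\lambda+O(\lambda^{-1}\ep_*^2)=\Sigma+2J\otimes J+O(\lambda^{-1}\ep_*^2).
\end{equation}

\begin{lemma}\label{le:cg}
There are a scalar $C_0$ and a vector $C_1$, both $O(\lambda\ep_*^2)$, such that
\begin{equation}\label{eq:equi}
\ell_\lambda=|v_\lambda|^2-\tfrac12\eta_\lambda^2+\partial_tC_0+\dv C_1+O(\lambda^{-1}\ep_*^2)
\end{equation}
and
\begin{equation}\label{eq:pseudo}
\partial_t(p_\lambda-\eta_\lambda v_\lambda)+\dv\big(\Sigma+c_\lambda I+O(\lambda^{-1}\ep_*^2)\big)=\nabla(\partial_tC_0+\dv C_1)+O(\lambda^{-2}\ep_*^2).
\end{equation}
Moreover $|c_\lambda|\le C\delta\tr\Sigma+O(\lambda^{-1}\ep_*^2)$, with $C$ absolute.
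\end{lemma}

\pf We have $|B|\ls\lambda^{-1}$, and each derivative of $k_\lambda$ gains a factor $\lambda^{-1}$. So \eqref{eq:mass} and \eqref{eq:bern} give $\partial_t\varphi_\lambda+\eta_\lambda=O(\lambda^{-1}\ep_*)$ and
$$\partial_t\eta_\lambda+2\dv v_\lambda=O(\lambda^{-2}\ep_*),\qquad\partial_tv_\lambda+\nabla\eta_\lambda=O(\lambda^{-2}\ep_*).$$
Since $v_\lambda$ is a gradient, it follows that
\begin{equation}\label{eq:long}
\partial_t(\eta_\lambda v_\lambda)+\dv(2v_\lambda\otimes v_\lambda)+\nabla(\tfrac12\eta_\lambda^2-|v_\lambda|^2)=O(\lambda^{-2}\ep_*^2).
\end{equation}

Write \eqref{eq:mass} as $\partial_t\eta+2\dv j'=h$, with $j'=j(u)+\frac12B\eta$. Then $\ell=\frac12\partial_t(\varphi\eta)+\dv(\varphi j')-\frac12\varphi h$. We convolve this identity with $k_\lambda$, and subtract the same identity written for $\varphi_\lambda,\eta_\lambda,j'_\lambda,h_\lambda$. This gives \eqref{eq:equi} with
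$$2C_0=(\varphi\eta)_\lambda-\varphi_\lambda\eta_\lambda,\qquad C_1=(\varphi j')_\lambda-\varphi_\lambda j'_\lambda .$$
These covariances are $O(\lambda\ep_*^2)$, and the covariance of $\varphi$ and $h$ is $O(\lambda^{-1}\ep_*^2)$. This follows from the Poincar\'e inequality on $B(x,2\lambda)$, since $\varphi$ oscillates by $O(\ep)$ on unit discs. To get \eqref{eq:pseudo}, convolve \eqref{eq:mom} with $k_\lambda$, subtract \eqref{eq:long}, and use \eqref{eq:Sig} and \eqref{eq:equi}.

Let $\ep'(x)=\sup_{B(x,3)}\ep\le\delta$. The kernel $k_\lambda$ varies by $O(\lambda^{-3})$ over unit distances. Hence $|c_\lambda|\le C(\ep'|Y|^2)_\lambda+O(\lambda^{-1}\ep_*^2)$. Inside the convolution at $x$ we use $|Y|^2\le2|Y-Y_\lambda(x)|^2+2|Y_\lambda(x)|^2$. The first term gives $C\delta\tr\Sigma$. The second gives $O(\ep_*^3)$, which is $O(\lambda^{-1}\ep_*^2)$. $\Box$

\smallskip
Let $M=\sup_{L\ge R_0}\mu(L)/(L\Lambda(L))$. It is finite because $\mu\ls D^6$.

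\begin{lemma}\label{le:mor}
Let $\lambda\ge R_0$, $64\le K\le\lambda^{1/4}$ and $L=K\lambda$. Then, with a constant independent of $K$,
$$\frac1L\int_0^{t_*}\!\!\int_{L/4<r<8L}\tr\Sigma\ls K^\kappa\big(1+M\Lambda(KL)\big)+K^{-1}M\Lambda(L).$$
\end{lemma}

\pf Let $f(r)=(r/L)^7(1+r/L)^{\kappa-7}$, so that $\kappa\le rf'/f\le7$. The field $f(r)x/r$ has a symmetric derivative which is at least $\kappa(f/r)I$, and its divergence is at most $8f/r$. We multiply this field by a cutoff supported in $4\lambda<r<2KL$ and equal to one for $8\lambda<r<KL$. We then test \eqref{eq:pseudo} against it.

If $\delta$ is small compared with $\kappa$, the tensor $\Sigma+c_\lambda I$ contributes at least $\frac\kappa2(f/r)\tr\Sigma$ where the cutoff equals one, up to an error $O(\lambda^{-1}\ep_*^2f/r)$. The terms at $t=0$ and $t=t_*$ are $O(K^\kappa)$ by (H1). The outer cutoff costs $O(K^\kappa M\Lambda(KL))$. All other terms, including the inner cutoff, are bounded by a constant times
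$$\int_0^{t_*}\!\!\int_{4\lambda<r<2KL}\frac fr\Big(\frac\lambda r+\frac r{\lambda^2}\Big)\ep_*^2 .$$
Here $r/\lambda^2\ls\lambda/r$, since $K^4\le\lambda$. A dyadic annulus of radius $r$ therefore contributes $\ls Mf(r)\Lambda(r)\lambda/r$. This is at most $K^{-1}M\Lambda(L)\min((r/L)^{1-2\kappa},L/r)$, which is summable. $\Box$

\smallskip
\noindent{\bf Proof of Theorem \ref{th:loc}.} Fix a large constant $K$. For $L\le KR_0$ and for $L\ge D^6$, the bound $\mu\ls D^6$ gives $\mu(L)\le C_KL\Lambda(L)$. Otherwise take $\lambda=L/K$. By Theorem \ref{th:lin},
$$\int_0^{t_*}\!\!\int_{r<8L}n^2+|J|^2\le C_K(\log D)^C\Big(L+\frac{D^6}{L^2}+\frac{D^{10}}{L^4}\Big)\le C_K(\log D)^CL\Lambda(L).$$
Since $\Lambda(KL)\le K^{-2\kappa}\Lambda(L)$, Lemma \ref{le:mor} and \eqref{eq:Sig} give
$$\int_0^{t_*}\!\!\int_{L/2<r<4L}\beta^2\ls M_1L\Lambda(L),\qquad M_1=K^{-\kappa}M+C_K(\log D)^C .$$
To bound $\eta$, test \eqref{eq:equi} against a cutoff which equals one for $0.9L<r<2.1L$ and is supported in $0.6L<r<3L$. By \eqref{eq:ell}, the integral of $\eta^2$ is bounded by the integrals of $n^2$, $\ep\beta$ and $K^{-1}\ep^2$ over $L/2<r<4L$, plus a boundary term $O(\lambda)$. Taking the supremum over $L$ we obtain
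$$M\ls M_1+(MM_1)^{1/2},$$
with a constant independent of $K$. For $K$ large this implies $M\ls(\log D)^C$.

Finally apply Lemma \ref{le:mor} with $L=R$, $\lambda=\lambda_0$ and $K=D^{6\sigma}$. Here $\Lambda(KR)\ls D^{8\kappa}$ and $\Lambda(R)\ls D^{5\sigma+9\kappa}$. By \eqref{eq:Sig}, the left side of \eqref{eq:short} is $O(RD^{10\kappa})=O(D^{2-\sigma/2})$. $\Box$

\section{Linear Estimates}\label{se:lin}

It remains to estimate the long waves. This section does not use Section \ref{se:loc}. Let $R_0\le\lambda\le D^6$ and $l\ge1$. A {\it kernel of order} $l$ is a function
$$\mathcal K(t,x)=\int e^{ix\cdot\xi-it\omega(\xi)}m(\xi)\,d\xi,\qquad|\partial^\alpha m(\xi)|\le C_{\alpha,i}|\xi|^{l-|\alpha|}(1+\lambda|\xi|)^{-i}\quad\mbox{for all }\alpha,i .$$

\begin{lemma}\label{le:ker}
A kernel of order $l$ satisfies
\begin{eqnarray}
\int_{|t|\le t_*}|\mathcal K(t,x)|\,dt&\ls&\lambda^{-l-1}\big((1+|x|/\lambda)^{-1/2}+\lambda^{-1}\big),\label{eq:K1}\\
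\sup_x\Big\|\int_0^t(\mathcal K(t-t')*F(t'))(x)\,dt'\Big\|_{L^2_t}&\ls&\lambda^{-l-1}\log D\ \|F\|_{L^2_tL^1_x},\label{eq:K2}\\
|\mathcal K(t,x)|&\ls&|x|^{-3}\qquad\mbox{for }|t|\le t_*,\ |x|\ge D^7.\label{eq:K3}
\end{eqnarray}
\end{lemma}

\pf The frequencies $|\xi|\gtrsim1$ contribute $O(D^{-100}(1+|x|)^{-3})$, by the rapid decay of $m$. Consider a dyadic piece $\mathcal K_N$, with symbol of size one supported in $|\xi|\sim N\le1$. The group velocity is comparable to one there. So, unless $|x|\sim|t|$, integration by parts gives
\begin{equation}\label{eq:nonst}
|\mathcal K_N(t,x)|\ls N^2(1+N|t|+N|x|)^{-10}.
\end{equation}
Stationary phase on the circle gives $\mathcal K_N=\mathcal K_++\mathcal K_-$, where
$$\mathcal K_\pm=\int_{y\sim N}e^{\pm iy|x|-it\omega(y)}m_\pm(y,x)\,dy,\qquad|\partial_y^im_\pm|\ls N^{1-i}(1+N|x|)^{-1/2}.$$
We take $\omega$ as the variable of integration, and note that $dy/d\omega=2^{-1/2}+O(N^2)$. By Plancherel's theorem,
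$$\|\mathcal K_\pm\|_{L^2(dt)}+\frac{\|(t\mp|x|/\sqrt2)\mathcal K_\pm\|_{L^2(dt)}}{N^{-1}+N^2|x|}\ls N^{3/2}(1+N|x|)^{-1/2}.$$
By Cauchy--Schwarz, $\int|\mathcal K_N|\,dt\ls N(1+N|x|)^{-1/2}+N^2$.

For the Duhamel operator, the time lags $t-t'\le1/N$ give a norm $O(N)$, because $|\mathcal K_N|\ls N^2$. Consider a dyadic range of lags $t-t'\sim L\ge1/N$. By \eqref{eq:nonst} and the $L^2$ bound above, $\sup_x\|\mathcal K_N\|_{L^2(t\sim L)}\ls NL^{-1/2}$. If $F$ is supported in a time interval of length $L$, Minkowski's inequality gives the bound $NL^{-1/2}\|F\|_{L^1_{t,x}}\ls N\|F\|_{L^2_tL^1_x}$. The outputs of disjoint intervals have bounded overlap, so this bound holds for every $F$. There are $O(\log D)$ values of $L$.

We multiply these bounds, and \eqref{eq:nonst}, by $N^l(1+\lambda N)^{-10}$ and sum over $N$. This proves the three estimates. $\Box$

\begin{theorem}\label{th:lin}
Let $R_0\le\lambda\le D^6$. The fields defined in \eqref{def:Z} satisfy
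\begin{eqnarray}
\sup_{|x|\le D^7}\|(n,\nabla\psi)(\cdot,x)\|_{L^2_t}&\ls&(\lambda^{-1/2}+D^3\lambda^{-2})\log^2D,\label{eq:low}\\
\|b(t)\|&\ls&(\lambda^{-1}+D^2\lambda^{-2})\log D .\label{eq:b1}
\end{eqnarray}
If $\max(D^2,100\lambda)\le L\le D^6$, then also
\begin{equation}\label{eq:b2}
\|b(t)\|_{L^2(L<r<2L)}\ls L^{-1}\log D+\lambda^{-1}\|\ep(t)\|_{L^2(L/4<r<8L)}.
\end{equation}
\end{theorem}

\pf We apply Duhamel's formula to \eqref{eq:Z}. The fields $n$ and $\nabla\psi$ are obtained from $\Re Z$ and $\Im Z$ by multipliers of order zero. In polar coordinates, Plancherel's theorem in $t$ gives
$$\sup_x\|(e^{-it\omega}f)(x)\|_{L^2(dt)}\ls\||\nabla|^{1/2}f\| .$$
At $t=0$ the fields $\tilde n,\tj$ are $O(\log D)$ in $L^1+L^2$. So the free wave contributes $O(\lambda^{-1/2}\log D)$.

The source $\tilde T$ enters through kernels of order one. By Lemma \ref{le:ext}, its $L^1$ norm on $r<D^8$ is $O(\log D)$, and we apply \eqref{eq:K2} there. Its norm on each further dyadic annulus is $O(1)$, and there we apply \eqref{eq:K3}. This proves \eqref{eq:low}.

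The field $b$ is the divergence free part of $k_\lambda*\tilde p$. Thus it is the convolution of $\tilde p$ with a kernel which is $O((\lambda+|x|)^{-2})$ and whose gradient is $O((\lambda+|x|)^{-3})$. For the part of $\tilde p$ in $r<5R_0$, we expand this kernel to first order. By \eqref{eq:near} that part contributes at most
$$C\big((\lambda+|x|)^{-2}+D^2(\lambda+|x|)^{-3}\big)\log D .$$
The rest of $\tilde p$ is $O_1(\ep^2+\ep/r)$. Its convolution with $k_\lambda$ has $L^2$ norm $O(\lambda^{-1}\log D)$, which proves \eqref{eq:b1}.

For \eqref{eq:b2}, the part of $\tilde p$ in $L/2<r<4L$ gives the last term, since the Helmholtz projection is bounded in $L^2$. The other dyadic annuli each carry an $L^1$ norm $O(1)$. By the decay of the kernel, together they contribute $O(L^{-2}\log D)$ pointwise. $\Box$

\end{document}
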